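\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\YES}{\mathsf{YES}}
\newcommand{\NO}{\mathsf{NO}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\lp}{lp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{result}{Result}

\title{Quantum space lower bounds: element distinctness, collisions and multi-pass streaming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
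\maketitle

\begin{abstract}
We prove time-space tradeoffs for element distinctness and for finding a single collision that hold for all quantum algorithms. An algorithm with $T$ queries and $S$ qubits of memory needs $T^2S=\Omega(n^{3/2})$ to decide whether $n$ elements are distinct, and $T^2S=\Omega(r^{3/4})$ to find a collision in a random string over an alphabet of size $r$. Hence the optimal query complexities $n^{2/3}$ and $r^{1/3}$ cannot be attained without polynomial memory. Our main tool is an inequality for matrix-valued functions over large alphabets. We then consider quantum streaming algorithms. For every constraint satisfaction problem and every constant number of passes, we show that beating the basic linear program requires $\Omega(n)$ qubits. In particular, an $(r-\varepsilon)$-approximation for Unique Games over $\Z_r$ requires linear quantum space, as Arunachalam and Doriguello conjectured for one pass.
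\end{abstract}

\section{Introduction}

We study how much memory a quantum algorithm needs in two models: \emph{streaming algorithms} and \emph{query algorithms}.

\emph{Streaming algorithms} for a constraint satisfaction problem (CSP) see the constraints one at a time and estimate the largest fraction that can be satisfied. Quantum memory sometimes gives an exponential saving over classical one-pass algorithms, for instance for Max-DiCut~\cite{KPV} and Max-$k$SAT~\cite{WY}. Arunachalam and Doriguello~\cite{AD} showed that an $(r-\varepsilon)$-approximation for Unique Games over $\Z_r$, with $n$ variables and constraints of arity $t$, needs $\Omega(n^{1-2/t})$ qubits in one pass. This bound is trivial for graphs, where $t=2$, and they conjectured that the truth is $\Omega(n)$. Kallaugher and Parekh~\cite{KP} proved a linear one-pass bound for Max-Cut.

\emph{Query algorithms} may read any part of the input at any time, in superposition. Two well-known speedups in this model use a lot of memory. Brassard, H{\o}yer, and Tapp~\cite{BHT} find a collision in a random string over $\Z_r$ with $O(r^{1/3})$ queries, and Ambainis~\cite{Amb} decides whether $n$ elements are distinct with $O(n^{2/3})$ queries. Both query bounds are optimal~\cite{AS,Zha15}, and both algorithms store about as many symbols as they query. With polylogarithmic memory, the best known algorithms make about $\sqrt r$ and $n$ queries. Whether the memory is necessary is an old question~\cite{GR,Aar}. It matters in cryptography, where it bears on the cost of quantum attacks on hash functions.

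The bound of~\cite{AD} comes from hypercontractivity for matrix-valued functions, which says that a state on few qubits knows little about a random string. That argument relies on each piece of the input being read only once. This leads to our main question: \emph{can one exploit the small size of a quantum memory when the algorithm may return to the same input?}

\subsection{Our results}

We answer this question in both models. We first prove an inequality for matrix-valued functions over $\Z_r^n$. It limits what a short computation can do with the symbols that a long computation has read. From it we derive time-space tradeoffs for element distinctness and for finding one collision. To our knowledge, these are the first tradeoffs for either problem that improve polynomially on the query lower bound and hold for all quantum algorithms. They do not match the best known algorithms, so the optimal tradeoff remains open.

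We then prove a linear space lower bound for quantum streaming algorithms. It holds for every CSP and every constant number of passes, and it includes the conjecture of~\cite{AD}. Both proofs track which input coordinates the state depends on, as in Zhandry's compressed oracle method~\cite{Zha19}, but they can be read independently.

\subsection{An inequality for matrix-valued functions}

Let $\varphi(x)$ be the purified state of an algorithm after $T$ queries to $x\in\Z_r^n$. Let $D_i\varphi(x)$ be the change in this state when $x_i$ is replaced by a random symbol $a$. Since $\varphi$ has degree at most $T$, we have $\sum_i\E\|D_i\varphi\|^2\le 2T$.

Now apply to $D_i\varphi$ a test $V(x,a)$ that a random symbol passes with probability at most $\lambda$. If the test merely checks whether $a$ lies in a fixed set, then each passing symbol costs a Grover search, and the sum drops to $O(T\sqrt\lambda)$. We show that nearly the same holds when the test acts on the memory and reads the input.

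\begin{result}[Theorem~\ref{thm:ineq}]\label{res:ineq}
Suppose the memory has $S$ qubits. Let $V(x,a)$ be contractions acting on the memory, of degree at most $\tau$ in $x$, such that $\|\E_aV(x,a)^\dagger V(x,a)\|\le\lambda$ for all but a $1/n$ fraction of $x$. Then
\[
\sum_{i=1}^n\E_{x,a}\|V(x,a)D_i\varphi(x)\|^2=O\big(T\sqrt\lambda+S^3\tau\big).
\]
\end{result}

For tests that do not read $x$, we evaluate the matrix Chernoff potential of Ahlswede and Winter~\cite{AW} on Zhandry's database. We reduce the general case to this one by resampling a small random set of coordinates and extrapolating in its density.

\subsection{Application: element distinctness and collisions}

Known quantum time-space tradeoffs concern problems with many outputs, such as sorting~\cite{KSW}, matrix problems~\cite{BKW}, and finding many collisions~\cite{HM}. Following Borodin and Cook~\cite{BC}, they cut the computation into blocks and show that each block produces few outputs. This gives nothing when there is a single output. For one collision and for element distinctness, Magniez and Zur~\cite{MZ} obtain tight tradeoffs for algorithms that satisfy a label-symmetry condition. We make no assumption on the algorithm.

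\begin{result}[Theorem~\ref{thm:ed}]
A bounded-error quantum algorithm for element distinctness on $\Z_r^n$, $r\ge10n^2$, with $T$ queries and $S$ qubits satisfies $T^2S=\Omega(n^{3/2})$.
\end{result}

\begin{result}[Theorem~\ref{thm:coll}]
A quantum algorithm with $T$ queries and $S$ qubits finds a collision in a uniformly random $x\in\Z_r^n$ with probability $O\big((T^2S)^{4/3}/r\big)$. Constant success probability requires $T^2S=\Omega(r^{3/4})$.
\end{result}

With subpolynomial memory, the two problems therefore need $n^{3/4-o(1)}$ and $r^{3/8-o(1)}$ queries. Query-optimal algorithms need $\Omega(n^{1/6})$ and $\Omega(r^{1/12})$ qubits.

To prove these results we plant a symbol $a$ in two positions and bound the second difference $\sum_{i\ne j}\E\|D_iD_j\varphi\|^2$. Without a space bound this is $O(T^3)$, which gives the usual query lower bounds. We cut the algorithm into blocks of $\tau$ queries. The squared response of a block to a planted symbol is $O(\tau^2)$ at worst, but only $O(S\tau)$ for a random symbol, whatever the memory contains. Result~\ref{res:ineq} then shows that few of the symbols read before the block can produce a large response.

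\subsection{Streaming algorithms}

Classically, the approximation threshold of a streaming CSP is given by its basic linear program (LP). Fei, Minzer, and Wang~\cite{FMWa} approach the integrality ratio of this LP with $O(1)$ passes and $O(\log n)$ bits. After linear lower bounds for Max-Cut~\cite{KK} and Unique Games~\cite{CGSVV}, beating the LP was shown to need $\Omega(n)$ bits in one pass~\cite{STV,FMWb}, and $n2^{-O(p)}$ bits in $p$ passes~\cite{FMWb}. We show that for a constant number of passes, quantum memory does not move this threshold.

\begin{result}[Theorem~\ref{thm:stream}, Corollary~\ref{cor:ug}]
For every CSP and every constant $p$, a $p$-pass quantum streaming algorithm that beats the integrality ratio of the basic LP by a constant uses $\Omega(n)$ qubits, even on randomly ordered streams. This includes $(r-\varepsilon)$-approximation of Unique Games over $\Z_r$ for every $r\ge2$ and every arity $t\ge2$.
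\end{result}

Our hard distribution is that of~\cite{FMWa,FMWb}, with independent samples in place of matchings. Its $\YES$ and $\NO$ cases differ only on cycles. We choose a purification in which the state depends on a small fraction of the constraints, and then show that these constraints rarely cover a cycle. The last step is a quantum counterpart of the component-growing analysis of~\cite{KK}.

\subsection{Future work}

\emph{\textbf{1.} Optimal tradeoffs.} The algorithms of~\cite{Amb,BHT} achieve $T^2S=\widetilde O(n^2)$ and $T^2S=\widetilde O(r)$. Are these optimal? Our proof uses blocks of a single length, and one could hope to apply it at all scales at once.

\emph{\textbf{2.} Promise problems.} Is there a similar tradeoff for distinguishing one-to-one from two-to-one strings?

\emph{\textbf{3.} More passes.} Our streaming constant decays much faster with $p$ than the classical one. Does the bound $n2^{-O(p)}$ hold for quantum algorithms?

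\section{Preliminaries}

Let $[n]\triangleq\{1,\dots,n\}$ and $\omega_r\triangleq e^{2\pi \mathrm{i}/r}$. All Hilbert spaces are finite-dimensional. For a matrix, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Frobenius norm. Expectations are uniform unless stated otherwise.

For a vector-valued function $F$ on a finite product $\Omega^n$, let $\|F\|^2\triangleq\E_x\|F(x)\|^2$. Let $E_i$ average over coordinate $i$, and let $\Pi_i\triangleq I-E_i$. For $A\subseteq[n]$, write $E_A\triangleq\prod_{i\in A}E_i$ and $\Pi_A\triangleq\prod_{i\in A}\Pi_i$. Then $F=\sum_A\Pi_AE_{[n]\setminus A}F$ is an orthogonal decomposition. The \emph{degree} of $F$ is the largest $|A|$ with a nonzero term. Over $\Z_r^n$ it is the largest Hamming weight in the Fourier support. Degrees of matrix-valued functions are defined in the same way and are subadditive under products.

For $x\in\Z_r^n$ and $a\in\Z_r$, let $x^i$ be $x$ with $x_i$ replaced by $a$. Let $x^{ij}$ be $x$ with both $x_i$ and $x_j$ replaced by the same $a$. We define $D_iF(x)\triangleq F(x^i)-F(x)$, leaving $a$ implicit. If $F$ has degree at most $d$, then
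\begin{equation}\label{eq:inf}
\sum_i\E_{x,a}\|D_iF(x)\|^2=2\sum_i\|\Pi_iF\|^2\le2d\|F\|^2 .
\end{equation}

\begin{definition}[Query algorithm]
An algorithm with space $S$ has memory $\M=\C^n\otimes\C^r\otimes\C^w$ of dimension at most $2^S$. It alternates arbitrary input-independent quantum channels on $\M$ with $T$ queries $O_x|i,u,z\rangle=\omega_r^{ux_i}|i,u,z\rangle$, and then measures.
\end{definition}

The channels may depend on the time step, and they may measure or discard qubits. Classical memory counts towards $S$. The usual additive oracle is equivalent to $O_x$ by a Fourier transform. Note that $n\le2^S$.

We purify each channel with a fresh environment. The state after $t$ queries is then a unit vector $\varphi_t(x)=W_tO_x\varphi_{t-1}(x)$ of degree at most $t$, where the $W_t$ are isometries. Operators on $\M$ act as the identity on the environment. We write $P_i$ and $P_R$ for the projectors onto query position $i$ and onto query positions in $R\subseteq[n]$.

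\begin{fact}[see~\cite{Bha}]\label{fact:gt}
For Hermitian $A,B$ we have the Golden--Thompson inequality $\Tr e^{A+B}\le\Tr(e^Ae^B)$. If $B\succeq0$, then $\Tr e^{A+B}\ge\Tr e^A$.
\end{fact}

\begin{fact}\label{fact:markov}
Let $q$ be a polynomial of degree at most $m$ with coefficients in a Hilbert space, and let $b>0$. Then $\|q(s)\|\ge\|q(0)\|/2$ for some $s\in[b/(4m^2),b]$.
\end{fact}

Indeed, Markov's inequality for polynomials gives $\max_{[0,b]}\|q'\|\le(2m^2/b)\max_{[0,b]}\|q\|$. So $\|q\|$ keeps half of its maximum within distance $b/(4m^2)$ of a maximizer.

We also use the chain rule and strong subadditivity for quantum mutual information, in nats, and the following standard facts.

\begin{fact}[see~\cite{Wat,CL}]\label{fact:info}
(a) For states $\rho,\sigma$ we have $\|\sqrt\rho-\sqrt\sigma\|_2^2\le D(\rho\|\sigma)$. (b) We have $I(X;B\mid A)\le2\ln\dim B$. (c) Two purifications of the same state, on a common purifying register, differ by a unitary on that register.
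\end{fact}

\section{An Inequality for Matrix-Valued Functions}

In this section we prove Result~\ref{res:ineq}. We first treat tests that do not read the input, and then reduce to that case.

\subsection{Tests that do not read the input}

\begin{lemma}\label{lem:chernoff}
Fix $R\subseteq[n]$ and the entries of $x$ outside $R$, and let $x_R$ be uniform. Let $0\preceq B(a)\preceq I$, for $a\in\Z_r$, be operators on $\M$ with $\|\E_aB(a)\|\le\lambda$. Then
\[
\sum_{i\in R}\E_{x_R}\big\langle\Pi_i\varphi_t(x),B(x_i)\Pi_i\varphi_t(x)\big\rangle\le S+10\sqrt\lambda\sum_{j<t}\E_{x_R}\|P_R\varphi_j(x)\|^2 .
\]
\end{lemma}

\begin{proof}
For scalar functions $F$ on $\Z_r$, the map
\[
F\mapsto(\E F)|\bot\rangle+r^{-1/2}\sum_a\big(F(a)-\E F\big)|a\rangle
\]
is an isometry. Applying it in every coordinate of $R$ turns $\varphi_j$ into a unit vector $\sum_d|d\rangle\otimes\varphi_{j,d}$, where $d$ ranges over the \emph{databases} $(\Z_r\cup\{\bot\})^R$. Define
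\[
B_d\triangleq\sum_{i:\,d_i\ne\bot}B(d_i),\qquad\Phi(d)\triangleq\ln\Tr e^{B_d},\qquad\Phi_j\triangleq\sum_d\|\varphi_{j,d}\|^2\,\Phi(d),
\]
where the trace is over $\M$. The left-hand side of the lemma equals $\sum_d\langle\varphi_{t,d},B_d\varphi_{t,d}\rangle$. This is at most $\Phi_t$, because $\|B_d\|\le\Phi(d)$. Initially the database is empty, so $\Phi_0\le S$. The isometries $W_j$ preserve the weight of each database, so it remains to bound the effect of one query.

Split the state according to a basis state of the memory and environment, with query register $(i,u)$. If $i\notin R$, the query is a fixed phase. If $i\in R$, split further according to the database outside $i$. Each resulting component is a scalar function $F$ of $x_i$, which the query replaces by $F'(a)=\omega_r^{ua}F(a)$.

Let $d$ be this database with $\bot$ in position $i$, and let $g(a)$ be the increase of $\Phi$ when that $\bot$ is replaced by $a$. The component contributes $\Phi(d)\|F\|^2+\E_ag(a)|F(a)-\E F|^2$ to the potential. Put $\rho\triangleq e^{B_d}/\Tr e^{B_d}$. By Fact~\ref{fact:gt} and $e^{B(a)}\preceq I+2B(a)$,
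\[
0\le g(a)\le\ln\Tr\big(\rho e^{B(a)}\big)\le2\Tr(\rho B(a)).
\]
Since $\Tr(\rho B(a))\le1$, we get $\|g\|^2\le4\E_a\Tr(\rho B(a))\le4\lambda$.

Now $|F'(a)|=|F(a)|$, and both $|\E F|$ and $|\E F'|$ are at most $\|F\|$. Expanding the squares, the contribution of the component grows by at most
\[
4\|F\|\,\E_ag(a)|F(a)|+\|F\|^2\,\E_ag(a)\le5\|g\|\,\|F\|^2\le10\sqrt\lambda\,\|F\|^2 .
\]
The components with $i\in R$ have total squared norm $\E_{x_R}\|P_R\varphi_j(x)\|^2$, which proves the lemma.
\end{proof}

\subsection{Tests of low degree}

\begin{theorem}\label{thm:ineq}
Let $\varphi$ be the state of a space-$S$ algorithm after at most $T$ queries, and let $\tau\ge1$ and $\lambda\in[0,1]$. Let $V(x,a)$ be linear maps from $\M$ to a fixed Hilbert space such that $\|V(x,a)\|\le1$, each $V(\cdot,a)$ has degree at most $\tau$, and
\[
\Pr_x\Big[\big\|\E_aV(x,a)^\dagger V(x,a)\big\|>\lambda\Big]\le\frac1n .
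\]
Then $\sum_i\E_{x,a}\|V(x,a)D_i\varphi(x)\|^2=O(T\sqrt\lambda+S^3\tau)$.
\end{theorem}

\begin{proof}
Call $x$ \emph{bad} if the event above occurs. Put $\varphi^{(i)}\triangleq\Pi_i\varphi$, so that $\|\varphi^{(i)}(x)\|\le2$ and $D_i\varphi(x)=\varphi^{(i)}(x^i)-\varphi^{(i)}(x)$. The second term does not depend on $a$, so \eqref{eq:inf} gives
\[
\sum_i\E_{x,a}\|V(x,a)\varphi^{(i)}(x)\|^2\le\lambda T+4 .
\]

We turn to the first term. Let $x\langle R\rangle$ be $x$ with the entries in $R$ replaced by fresh uniform symbols. For $s\in[0,1]$, let $R$ contain each position independently with probability $s$, and define
\[
V_{i,s}(x)\triangleq\E\,V\big(x\langle R\cup\{i\}\rangle,x_i\big),\qquad z(s)\triangleq\big(x\mapsto V_{i,s}(x)\varphi^{(i)}(x)\big)_{i\in[n]} .
\]
The expectation is over $R$ and the fresh symbols. Exchanging the names of $x_i$ and $a$ shows that
\[
\sum_i\E_{x,a}\|V(x,a)\varphi^{(i)}(x^i)\|^2=\sum_i\E\big\|V(x\langle\{i\}\rangle,x_i)\varphi^{(i)}(x)\big\|^2 .
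\]
To match this expression, we keep the fresh symbol in position $i$ as an extra uniform argument of $V_{i,s}$ and of $z(s)$, and average only over the other fresh symbols. With this convention the quantity to be bounded is exactly $\|z(0)\|^2$.

\textbf{Step I} (positive $s$). By Jensen's inequality,
\[
\|z(s)\|^2\le\sum_i\E\big\|V(x\langle R\cup\{i\}\rangle,x_i)\varphi^{(i)}(x)\big\|^2=\frac1s\,\E\sum_{i\in R}\big\|V(x\langle R\rangle,x_i)\varphi^{(i)}(x)\big\|^2 .
\]
The first argument of $V$ is uniform, so the terms in which it is bad contribute at most $4$ in total.

For the other terms, condition on $R$ and on $x'=x\langle R\rangle$. This fixes $x$ outside $R$ and leaves $x_R$ uniform, so Lemma~\ref{lem:chernoff} applies with $B(a)=V(x',a)^\dagger V(x',a)$. When we remove the conditioning, $R$ is independent of $x$, and so $\E\|P_R\varphi_j(x)\|^2=s$. Hence
\begin{equation}\label{eq:zs}
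\|z(s)\|^2\le S/s+10T\sqrt\lambda+4 .
\end{equation}

\textbf{Step II} (extrapolation). Fix $x_i$ and the fresh symbol in position $i$. Resampling the other coordinates multiplies the component of $V$ on a set $A$ by $(1-s)^{|A|}$, and $|A|\le\tau$. So $z$ is a polynomial in $s$.

For complex $s$ with $|s|\le1/\tau$, orthogonality of the components gives $\E\|V_{i,s}\|_2^2\le e^22^S$. Therefore $\|z(s)\|^2\le4ne^22^S\le4^{S+3}$ on this disc. Let $q$ be the Taylor polynomial of $z$ at $0$ of degree $m=S+3$. By Cauchy's estimates, $\|z(s)-q(s)\|\le2^{S+3}2^{-m}=1$ for $s\in[0,1/(2\tau)]$.

Fact~\ref{fact:markov} now gives an $s$ with $1/(8m^2\tau)\le s\le1/(2\tau)$ and
\[
\|z(0)\|=\|q(0)\|\le2\|z(s)\|+2 .
\]
Together with \eqref{eq:zs}, this proves the theorem.
\end{proof}

\subsection{Operator norms from low-degree states}

To verify the hypothesis of Theorem~\ref{thm:ineq}, we need bounds that hold for every memory state. The next lemma reduces them to bounds for states of low degree. It is a trace-moment form of the arguments used against quantum advice in~\cite{CGLQ,Liu}.

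\begin{lemma}\label{lem:moment}
Let $G(x)\succeq0$ be operators on $\M$ such that $G$ has degree at most $\Delta$. Suppose that $\E_x\langle F(x),G(x)F(x)\rangle\le\Lambda\|F\|^2$ for every $F:\Z_r^n\to\M$ of degree at most $2S\Delta$. Then $\E_x\|G(x)\|\le2\Lambda$ and $\Pr_x[\|G(x)\|>2\Lambda]\le2^{-S}$.
\end{lemma}

\begin{proof}
View $G$ as a multiplication operator, and let $Q$ project onto functions of degree at most $2S\Delta$. The hypothesis says that $0\preceq QGQ\preceq\Lambda I$. For a constant function $v$ we have $G^{2S}v=(QGQ)^{2S}v$. Summing over an orthonormal basis of $\M$,
\[
\E_x\|G(x)\|^{2S}\le\E_x\Tr G(x)^{2S}\le2^S\Lambda^{2S}.
\]
Jensen's inequality gives the first claim and Markov's inequality gives the second.
\end{proof}

\section{Element Distinctness and Collisions}

\subsection{The effect of a planted collision}

Our progress measure is
\[
\Gamma(F)\triangleq\Big(\sum_{i\ne j}\E_{x,a}\|D_iD_jF(x)\|^2\Big)^{1/2},\qquad D_iD_jF(x)=F(x^{ij})-F(x^i)-F(x^j)+F(x).
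\]
For a matrix-valued $U$ and $i\ne j$, expanding both sides verifies the product rule
\begin{equation}\label{eq:product}
\begin{split}
D_iD_j(UF)={}&U(x^{ij})\,D_iD_jF+(D_jU)(D_iF)+(D_iU)(D_jF)\\
&+(D_iD_jU)\big(F(x^i)+F(x^j)-F(x)\big).
\end{split}
\end{equation}
A \emph{block} is a product $U(x)$ of at most $\tau$ consecutive steps $W_tO_x$. It is an isometry from $\M$ to $\M$ tensored with a fresh environment, and it has degree at most $\tau$.

\begin{lemma}\label{lem:block}
Let $U$ be a block, and let $F:\Z_r^n\to\M$ have degree at most $d$ and $\|F\|=1$. Then:
\begin{enumerate}
\item[(a)] $\sum_j\|D_jU(x)v\|^2\le4\tau^2\|v\|^2$ for all $x$, $a$ and all vectors $v$;
\item[(b)] $\sum_j\E\|D_jU(x)F(x)\|^2\le8d+4\tau$;
\item[(c)] $\sum_{i\ne j}\E\|D_iD_jU(x)F(x)\|^2\le16\tau^2(8d+4\tau)$;
\item[(d)] $\sum_{i\ne j}\E\|D_iD_jU(x)F(x^i)\|^2\le32\tau^2(10d+4\tau)$.
\end{enumerate}
In all four statements the differences act on $U$ only.
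\end{lemma}

\begin{proof}
We use that $\|(D_jO_x)v\|\le2\|P_jv\|$, and that $D_iD_jO_x=0$ for $i\ne j$. Let $U_t$ consist of the first $t$ steps of $U$.

(a) The hybrid argument~\cite{BBBV} gives $\|D_jU(x)v\|\le2\sum_{t<\tau}\|P_jU_t(x)v\|$. Apply Cauchy--Schwarz and sum over $j$.

(b) We have $(D_jU)F=D_j(UF)-U(x^j)D_jF$. Apply \eqref{eq:inf} to $UF$ and to $F$.

(c) The product rule for a single step gives
\[
D_iD_jU_{t+1}=W\big[O_{x^{ij}}D_iD_jU_t+(D_jO_x)(D_iU_t)+(D_iO_x)(D_jU_t)\big],
\]
where $W$ is the isometry of that step. By (b),
\[
\sum_{i\ne j}\E\|(D_jO_x)(D_iU_t)F\|^2\le4\sum_i\E\|(D_iU_t)F\|^2\le4(8d+4\tau).
\]
So each step increases the square root of the sum in (c) by at most $4\sqrt{8d+4\tau}$.

(d) Applying (a) at $x$ and at $x^i$ gives $\sum_{j\ne i}\|D_iD_jU(x)v\|^2\le16\tau^2\|v\|^2$. Now write $F(x^i)=F(x)+D_iF(x)$, and use (c) and \eqref{eq:inf}.
\end{proof}

We next bound the progress made by a block when it acts on the actual state of the algorithm, whose degree can be much larger than $S\tau$.

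\begin{lemma}\label{lem:progress}
Let $\varphi$ be the state of a space-$S$ algorithm after at most $T$ queries, and let $U$ be the next block. Then
\[
\Gamma(U\varphi)\le\Gamma(\varphi)+O\Big(\big(S^3\tau^3+T\sqrt{S\tau^3}\big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
We apply the triangle inequality to \eqref{eq:product} with $F=\varphi$. The first term contributes $\Gamma(\varphi)$, since $U(x^{ij})$ is an isometry.

For the last term, consider the operator
\[
G(x)\triangleq\sum_{i\ne j}\E_a(D_iD_jU)^\dagger(D_iD_jU)
\]
on $\M$. It has degree at most $2\tau$. Lemma~\ref{lem:moment} and Lemma~\ref{lem:block}(c), with $d=4S\tau$, give $\E\|G(x)\|=O(S\tau^3)$. Since $\varphi(x)$ is a unit vector for every $x$, it follows that
\[
\sum_{i\ne j}\E\|(D_iD_jU)\varphi(x)\|^2=O(S\tau^3).
\]

To handle $\varphi(x^i)$, exchange the names of $x_i$ and $a$ in the $(i,j)$ summand of $G$, and call the resulting operator $G'(x)$. For every $F$,
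\[
\E\langle F(x),G'(x)F(x)\rangle=\sum_{i\ne j}\E\|(D_iD_jU)F(x^i)\|^2 .
\]
In $G'$, the block is evaluated on strings whose entries are either $a$ or single entries of $x$. So $G'$ also has degree at most $2\tau$. Lemma~\ref{lem:moment} and Lemma~\ref{lem:block}(d) give the same bound $O(S\tau^3)$. The term with $\varphi(x^j)$ is symmetric.

The two middle terms of \eqref{eq:product} remain. Let $V(x,a)$ be the column of operators $\big(D_jU(x)/(2\tau)\big)_{j\in[n]}$. It has degree at most $\tau$, and it is a contraction by Lemma~\ref{lem:block}(a). By Lemma~\ref{lem:moment} and Lemma~\ref{lem:block}(b), we have $\|\E_aV^\dagger V\|\le18S/\tau$ except with probability $2^{-S}\le1/n$. Theorem~\ref{thm:ineq} with $\lambda=\min(1,18S/\tau)$ gives
\[
\sum_{i\ne j}\E\|(D_jU)(D_i\varphi)\|^2\le4\tau^2\sum_i\E\|V(x,a)D_i\varphi\|^2=O\big(T\sqrt{S\tau^3}+S^3\tau^3\big).\qedhere
\]
\end{proof}

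\begin{theorem}\label{thm:gamma}
The final state of an algorithm with $T\ge1$ queries and space $S$ satisfies $\Gamma(\varphi_T)^2=O\big((T^2S)^{4/3}\big)$.
\end{theorem}

\begin{proof}
Lemma~\ref{lem:block}(c) with $\tau=T$ and $d=0$ gives $\Gamma(\varphi_T)^2\le64T^3$. This suffices when $T\le S^{5/2}$.

Otherwise, cut the algorithm into at most $2T/\tau$ blocks, where $\tau=\lceil T^{2/3}S^{-5/3}\rceil$. Since $\Gamma(\varphi_0)=0$, Lemma~\ref{lem:progress} gives
\[
\Gamma(\varphi_T)^2=O\Big(T^2\big(S^3\tau+T\sqrt{S/\tau}\big)\Big)=O\big(T^{8/3}S^{4/3}\big).\qedhere
\]
\end{proof}

\subsection{The time-space tradeoffs}

\begin{theorem}\label{thm:ed}
Let $r\ge10n^2$. Suppose an algorithm with $T$ queries and space $S$ decides, with error at most $1/3$, whether the entries of $x\in\Z_r^n$ are distinct. Then $T^2S=\Omega(n^{3/2})$.
\end{theorem}

\begin{proof}
A uniform $x$ has distinct entries with probability at least $19/20$, while $x^{ij}$ never does. For uniform $x$, $a$ and $i\ne j$, the average acceptance probabilities on these two inputs therefore differ by at least $1/4$. The difference in acceptance probability between two unit vectors is at most their distance.

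Since $\varphi_T(x^{ij})-\varphi_T(x)=D_iD_j\varphi_T+D_i\varphi_T+D_j\varphi_T$, we get from \eqref{eq:inf} that
\[
\frac14\le\frac{\Gamma(\varphi_T)}{\sqrt{n(n-1)}}+2\sqrt{\frac{2T}{n}} .
\]
So $T=\Omega(n)$ or $\Gamma(\varphi_T)=\Omega(n)$. In the first case we are done, and in the second we apply Theorem~\ref{thm:gamma}.
\end{proof}

\begin{theorem}\label{thm:coll}
For uniform $x\in\Z_r^n$, an algorithm with $T\ge1$ queries and space $S$ outputs $i\ne j$ with $x_i=x_j$ with probability $O\big((T^2S)^{4/3}/r\big)$.
\end{theorem}

\begin{proof}
Purify the final measurement, and let $Q_{ij}$ project onto the output $(i,j)$. Conditioned on $x_i=x_j$, the input is distributed as $x^{ij}$. So the success probability is
\[
\frac1r\sum_{i\ne j}\E\|Q_{ij}\varphi_T(x^{ij})\|^2 .
\]
Write $\varphi_T(x^{ij})=D_iD_j\varphi_T+\varphi_T(x^i)+\varphi_T(x^j)-\varphi_T(x)$. The string $x^i$ is uniform, so
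\[
\sum_{i\ne j}\E\|Q_{ij}\varphi_T(x^i)\|^2=\sum_{i\ne j}\E\|Q_{ij}\varphi_T(x)\|^2\le1,
\]
and the same holds for $x^j$. By the triangle inequality the success probability is at most $(\Gamma(\varphi_T)+3)^2/r$. Now apply Theorem~\ref{thm:gamma}.
\end{proof}

Both proofs use fixed input distributions. They therefore also apply to algorithms with free access to an input-independent random string of any length.

\section{Multi-Pass Quantum Streaming}

Fix a finite family $\mathcal F$ of $k$-ary predicates over a finite alphabet $\Sigma$. An instance $\mathcal I$ is a list of constraints, each of which applies a predicate to $k$ distinct variables. Its value $\val(\mathcal I)$ is the largest fraction of constraints satisfied by one assignment.

A solution of the \emph{basic LP} gives each variable a distribution on $\Sigma$, and each constraint a distribution on $\Sigma^k$ with those marginals. We write $\lp(\mathcal I)$ for the largest average probability with which the constraints are satisfied in such a solution. The integrality ratio is $\inf_{\mathcal I}\val(\mathcal I)/\lp(\mathcal I)$.

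A $p$-pass quantum streaming algorithm sees the list $p$ times in the same order. On each constraint it applies a channel, depending on the constraint and the pass, to its $S$ qubits. At the end it applies a last channel and measures one qubit.

\begin{theorem}\label{thm:stream}
Fix an instance $\mathcal I$, an integer $p\ge1$, and $\varepsilon>0$ with $\val(\mathcal I)+\varepsilon<\lp(\mathcal I)-\varepsilon$. Suppose a $p$-pass quantum streaming algorithm distinguishes, with probability $2/3$, $n$-variable instances of value at least $\lp(\mathcal I)-\varepsilon$ from those of value at most $\val(\mathcal I)+\varepsilon$. Then it uses $\Omega(n)$ qubits, even if the order of the stream is uniformly random.
\end{theorem}

\begin{corollary}\label{cor:ug}
For constants $r,t\ge2$, $p\ge1$ and $\varepsilon>0$, a $p$-pass quantum $(r-\varepsilon)$-approximation for Unique Games with linear constraints of arity $t$ over $\Z_r$ uses $\Omega(n)$ qubits.
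\end{corollary}

\begin{proof}
Take $t$ variables and the $r$ constraints $x_1+\dots+x_t=b$, for $b\in\Z_r$. The value is $1/r$. The LP value is $1$, because the uniform distribution on the solutions of each constraint has uniform marginals.
\end{proof}

The rest of this section proves Theorem~\ref{thm:stream}. Our instances have variables $V\times[n]$, where $V$ is the variable set of $\mathcal I$. This changes $n$ by a constant factor. Throughout, $n$ is large in terms of all constants.

\subsection{Input distributions}

Take a rational optimal LP solution with common denominator $q$. For each $v\in V$, choose a map $\pi_v:\Z_q\to\Sigma$ that sends the uniform distribution to the distribution of $v$. For a constraint $i$ on variables $v_1,\dots,v_k$, sample from its LP distribution and choose independent uniform preimages under the maps $\pi_{v_j}$. This defines a distribution $\mu_i$ on $\Z_q^k$ with uniform marginals.

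A \emph{token} is a triple $(i,u,b)$, where $i$ is a constraint of $\mathcal I$, $u\in[n]^k$ and $b\in\Z_q^k$. Its $j$th \emph{slot} has \emph{name} $u_j$ and refers to the variable $(v_j,u_j)$. For constants $D$ and $K$, there are $K$ players, each of whom holds $m=\lceil Dn/K\rceil$ tokens. Let $y$ be the list of all $Km\le2Dn$ tokens.
\begin{itemize}
\item $\NO$ distribution: the tokens are independent and uniform.
\item $\YES$ distribution: choose $z\in\Z_q^{V\times[n]}$ uniformly. Given $z$, the tokens are independent, with density $W_z(i,u,b)=q^k\mu_i\big((z_{v_j,u_j})_{j\in[k]}-b\big)$ relative to the uniform distribution.
\end{itemize}
To form the stream, each player privately replaces each of its tokens by a uniform one with probability $\eta=\varepsilon/2$. Every resulting token with $b=0$ contributes the predicate of $i$ applied to its $k$ variables. In both cases the stream is exchangeable, so its order is uniformly random.

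\begin{lemma}\label{lem:gap}
If $D$ is large in terms of $\mathcal I$ and $\varepsilon$, then with probability $1-o(1)$ the stream has value at least $\lp(\mathcal I)-\varepsilon$ in the $\YES$ case and at most $\val(\mathcal I)+\varepsilon$ in the $\NO$ case.
\end{lemma}

\begin{proof}
With probability $1-o(1)$, the string $z$ is $o(1)$-close to equidistributed on every set $\{v\}\times[n]$. A $\YES$ token then yields a constraint with probability $q^{-k}+o(1)$. It yields a constraint satisfied by the assignment $(v,u)\mapsto\pi_v(z_{v,u})$ with probability at least $(1-\eta)q^{-k}\lp(\mathcal I)-o(1)$. The law of large numbers gives the first claim.

A $\NO$ token yields a constraint with probability $q^{-k}$. Given any assignment, choosing one random copy of each $v$ produces an assignment to $\mathcal I$. So the token yields a satisfied constraint with probability at most $q^{-k}\val(\mathcal I)$. Hoeffding's inequality and a union bound over the $|\Sigma|^{|V|n}$ assignments give the second claim.
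\end{proof}

We fix this $D$ and choose the other constants as follows. Put $C\triangleq8eDk(8e)^k9^p$ and $\gamma\triangleq3p^{L+1}/(L+1)!$. Since $\gamma^{1/L}\to0$ as $L\to\infty$, we can choose $L$ with
\begin{equation}\label{eq:L}
C\gamma^{1/(40L)}\le(100q^k)^{-1}.
\end{equation}
We then choose $K$ large and $\beta>0$ small, so that
\begin{equation}\label{eq:K}
\beta+(4L+2)/K\le\gamma/3,\qquad2Dk(1/K+2\beta)\le\sqrt\gamma .
\end{equation}

\subsection{A purification of low degree}

The algorithm gives a protocol with $Kp$ turns. At turn $t$, player $\kappa(t)\equiv t\pmod K$ receives the memory and applies an isometry $U_t$ that depends only on that player's tokens. It acts on the memory and on a private register, which holds the player's purified noise and the environments of the channels. Let $\varphi_t(y)$ be the resulting unit vector. Norms of functions of $y$ refer to the $\NO$ distribution unless stated otherwise.

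\begin{lemma}\label{lem:gauge}
Without changing the output distribution on any $y$, the $U_t$ can be chosen so that $\sum_e\|\Pi_e\varphi_t\|^2\le2pS/\eta$ for every $t$, where $e$ ranges over the tokens of player $\kappa(t)$.
\end{lemma}

\begin{proof}
We treat the turns in increasing order. Let $x$ be the tokens of player $\kappa(t)$, let $x'$ be their noisy version, and let $J$ be the set of tokens that are not replaced. Let $\cR$ consist of the memory, the other private registers, and the other players' tokens held in uniform superposition. For fixed $x$, the function $\varphi_t$ is a purification of a state $\rho(x)$ on $\cR$.

The player has sent at most $pS$ qubits, so $I(x';\cR)\le2pS$ by Fact~\ref{fact:info}(b). Let $g(\theta)\triangleq\E_JI(x'_J;\cR)$, where $J$ is a random set of density $\theta$. Then
\[
g'(\theta)=\sum_e\E_JI(x'_e;\cR\mid x'_{J\setminus e}).
\]
The entries of $x'$ are independent, so each conditional information grows with $J$, and $g'$ is nondecreasing. Hence $g'(1-\eta)\le g(1)/\eta\le2pS/\eta$. Since $J$ is independent of $x$,
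\[
\sum_eI(x_e;\cR\mid x_{-e})\le\sum_eI(x_e;\cR\mid x_{-e},J)\le g'(1-\eta).
\]

The matrix $\sqrt{\rho(x)}$, viewed as a vector, also purifies $\rho(x)$. By Fact~\ref{fact:info}(c), after enlarging the private register, the player can move to this purification by a unitary that depends only on $x$. We append this unitary to turn $t$ and undo it at the start of the player's next turn. Then Fact~\ref{fact:info}(a) gives
\[
\|\Pi_e\varphi_t\|^2=\E\|\sqrt\rho-E_e\sqrt\rho\|_2^2\le\E\|\sqrt\rho-\sqrt{E_e\rho}\|_2^2\le\E D(\rho\|E_e\rho)=I(x_e;\cR\mid x_{-e}).\qedhere
\]
\end{proof}

Let $Q_\kappa$ project onto functions of degree at most $\beta m$ in the tokens of player $\kappa$. Define $\psi_0\triangleq\varphi_0$ and
\[
\psi_t\triangleq Q_{\kappa(t)}U_t\psi_{t-1},\qquad\chi_t\triangleq(I-Q_{\kappa(t)})U_t\psi_{t-1}.
\]
The isometry $U_t$ commutes with $Q_\kappa$ for $\kappa\ne\kappa(t)$. So $\psi_t$ has degree at most $\beta m$ in the tokens of every player.

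By Lemma~\ref{lem:gauge}, $\|(I-Q_{\kappa(t)})\varphi_t\|\le\delta$, where $\delta^2\triangleq2pS/(\eta\beta m)$. Induction on $t$ gives
\begin{equation}\label{eq:trunc}
\|\varphi_t-\psi_t\|\le t\delta,\qquad\|\chi_t\|\le t\delta .
\end{equation}
Let $P$ be the accepting projector. We call $\psi_t$, $\chi_t$ and $P\psi_t$ the \emph{outputs of turn $t$}.

\subsection{The state rarely depends on cycles}

A \emph{pattern} $\cE$ on a set $H$ of $\ell$ tokens is a family of disjoint \emph{classes} of slots, with the following properties. Each class has at least two slots, all from different tokens. Each token has at least two slots that lie in classes, and we call these slots \emph{active}. Two tokens are \emph{adjacent} if they share a class.

We also write $\cE$ for the event that the slots within each class have equal names. If there are $s$ active slots and $h$ classes, then $\Pr[\cE]=n^{-(s-h)}$. The \emph{excess} of the pattern is $\xi\triangleq s-h-\ell\ge0$.

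For $A\subseteq H$, let $\|F\|_A^2$ be the expectation of $\|F(y)\|^2$ conditioned on those equalities of $\cE$ that involve only tokens in $A$. Under such a conditioning, the classes get independent uniform names. Jensen's inequality therefore gives
\begin{equation}\label{eq:cond}
\|E_BF\|_A=\|E_BF\|_{A\setminus B}\le\|F\|_{A\setminus B}\qquad\text{for }B\subseteq A .
\end{equation}

Now fix a pattern on an abstract token set $[\ell]$, and a colouring $c:[\ell]\to[K]$. For $A\subseteq[\ell]$, define
\[
w(F,A)\triangleq m^{-|A|}\sum_\iota\|\Pi_{\iota(A)}F\|^2_{\iota(A)} .
\]
The sum is over injections $\iota$ that send each $a\in A$ to a token position of player $c(a)$.

\begin{lemma}\label{lem:rules}
(a) If $a\in A$ has no neighbour in $A$, then $w(\psi_t,A)\le\beta\,w(\psi_t,A\setminus\{a\})$.

(b) Let $F$ be an output of turn $t$, and let $A_t$ be the set of tokens in $A$ of colour $\kappa(t)$. Then $w(F,A)\le9^{|A_t|}w(\psi_{t-1},A')$ for some $A'$ with $A\setminus A_t\subseteq A'\subseteq A$.
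\end{lemma}

\begin{proof}
(a) The conditioning does not involve $a$. Fix $\iota$ on $A\setminus\{a\}$, and fix the values of those tokens. The remaining function has degree at most $\beta m$ in the tokens of player $c(a)$. So summing over $\iota(a)$ costs a factor of at most $\beta m$.

(b) Fix $\iota$, identify $A$ with its image, and put $A_0=A\setminus A_t$. On the range of $\Pi_A$, the operator $Q_{\kappa(t)}$ acts as a projector on the coordinates outside $A$. Hence $\|\Pi_AF\|_A\le\|\Pi_AU_t\psi_{t-1}\|_A$.

Expand $\Pi_{A_t}=\sum_{B\subseteq A_t}(-1)^{|B|}E_B$. The map $U_t$ commutes with $\Pi_{A_0}$ and is an isometry for each $y$. So \eqref{eq:cond} gives
\[
\|\Pi_AF\|_A\le\sum_{B\subseteq A_t}\|\Pi_{A_0}\psi_{t-1}\|_{A\setminus B}\le\sum_{B\subseteq A_t}\ \sum_{B'\subseteq A_t\setminus B}\|\Pi_{A_0\cup B'}\psi_{t-1}\|_{A_0\cup B'} .
\]
In the second step we inserted $\Pi_e+E_e$ for each $e\in A_t\setminus B$, and used \eqref{eq:cond} again. There are $3^{|A_t|}$ terms. Apply Cauchy--Schwarz and sum over $\iota$.
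\end{proof}

Call a token \emph{plain} if it has exactly two active slots and both of their classes have size two. A plain token has at most two neighbours. A \emph{centre} is a token such that all tokens within distance $L$ of it are plain. These tokens form its \emph{window}, which has size at most $2L+1$. For each pattern we fix a maximal family of centres with disjoint windows, and we let $\nu$ be its size.

\begin{lemma}\label{lem:windows}
We have $\ell\le20L(\nu+\xi)$. Moreover, if $F$ is an output of a turn and $A$ contains $\nu_A$ of the chosen centres, then $\E_cw(F,A)\le9^{p\ell}\gamma^{\nu_A}$ for a uniformly random colouring $c$.
\end{lemma}

\begin{proof}
In the incidence graph of tokens and classes, the degrees exceed $2$ by a total of $2\xi$. So at most $6\xi$ tokens are not plain, and they have at most $14\xi$ active slots. Every plain token that is not a centre is reached from one of these slots along a chain of at most $L$ plain tokens. Hence at most $20L\xi$ tokens are not centres. Each chosen window meets the windows of at most $4L+1$ centres. By maximality there are at most $(4L+1)\nu$ centres, which proves the first claim.

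Let $F$ be an output of turn $t$. Call a chosen window \emph{good} if the following hold:
\begin{enumerate}
\item None of its tokens has colour $\kappa(t)$.
\item Adjacent tokens in it have different colours.
\item No path of $L+1$ distinct tokens starting at its centre has colours congruent modulo $K$ to a strictly decreasing sequence in $[Kp]$.
\end{enumerate}
There are at most two such paths. So a window fails to be good with probability at most
\[
\frac{4L+2}{K}+2\binom{Kp}{L+1}K^{-(L+1)}\le\gamma-\beta,
\]
by \eqref{eq:K}. These events are independent for different windows.

Now run backwards in time. Apply Lemma~\ref{lem:rules}(b) at turn $t$, then remove all isolated tokens by part (a), then apply (b) at turn $t-1$, and so on. If a token survives to time $0$, then $w(F,A)=0$, because $\psi_0$ is constant. Otherwise each token of $A$ is removed either by (a), or by (b) at a turn congruent to its colour. Each player has $p$ turns, so the factors from (b) multiply to at most $9^{p\ell}$.

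We claim that in every good window with centre in $A$, some token is removed by (a). Suppose not. Then the centre is removed by (b), at a turn before $t$ by condition 1. It was not isolated at that moment, so it has a neighbour that is removed by (b) at the same turn or an earlier one. By condition 2 that turn is strictly earlier. Repeating this $L$ times gives a path that violates condition 3.

Thus each good window with centre in $A$ contributes a factor $\beta$. Taking the expectation over $c$, each window with centre in $A$ contributes at most $\beta+(\gamma-\beta)=\gamma$.
\end{proof}

For an output $F$ of a turn, define
\[
X_\ell\triangleq\sum_{|H|=\ell}\ \sum_{\cE\text{ on }H}\Pr[\cE]\sum_{A,B\subseteq H}\|\Pi_AF\|_A\,\|\Pi_BF\|_B .
\]
Let $X'_\ell$ be the part of this sum with $A\cup B=H$.

\begin{lemma}\label{lem:count}
We have $X_\ell\le C^\ell$ for $1\le\ell\le n/k$, and $X'_\ell\le(100q^k)^{-\ell}$ for every $\ell\ge1$.
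\end{lemma}

\begin{proof}
Order the tokens of $H$ and divide by $\ell!$. Fix an abstract pattern and $A,B\subseteq[\ell]$. By Cauchy--Schwarz and Lemma~\ref{lem:windows}, the sum over colourings and injections, divided by $\ell!$, is at most
\[
\frac{(Km)^\ell}{\ell!}\Big(\E_cw(F,A)\,\E_cw(F,B)\Big)^{1/2}\le\Big(\frac{2eDn}{\ell}\Big)^\ell9^{p\ell}\gamma^{(\nu_A+\nu_B)/2}.
\]
The number of patterns with $s$ active slots and $h$ classes is at most $2^{k\ell}h^s/h!\le(2e)^{k\ell}(k\ell)^{\ell+\xi}$. Each has probability $n^{-(\ell+\xi)}$. There are at most $4^{k\ell}$ pairs $(s,h)$ and $4^\ell$ pairs $(A,B)$. Hence $X_\ell$ and $X'_\ell$ are at most $C^\ell$ times the largest value of
\[
(k\ell/n)^\xi\,\gamma^{(\nu_A+\nu_B)/2}
\]
over their nonzero terms. This proves the first claim.

If $A\cup B=H$, then $\nu_A+\nu_B\ge\nu$. Also, $F$ has degree at most $\beta m$ in the tokens of all players but one. So a nonzero term has $\ell\le m+2K\beta m$, and \eqref{eq:K} gives $k\ell/n\le\sqrt\gamma$. The displayed factor is then at most $\gamma^{(\xi+\nu)/2}\le\gamma^{\ell/(40L)}$. The second claim follows from \eqref{eq:L}.
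\end{proof}

\subsection{Proving the streaming lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
The density of the $\YES$ distribution relative to the $\NO$ distribution is
\[
\cL(y)=\E_z\prod_eW_z(y_e)=\sum_H\cL_H(y),\qquad\cL_H(y)\triangleq\E_z\prod_{e\in H}\big(W_z(y_e)-1\big).
\]
We have $\cL_\emptyset=1$ and $|\cL_H|\le q^{k|H|}$, and $E_e\cL_H=0$ for every $e\in H$.

Call $H$ \emph{leafless} for $y$ if each of its tokens has at least two variables that occur in other tokens of $H$. Since $\mu_i$ has uniform marginals, the average of $W_z(y_e)$ over all but one of its variables is $1$. So $\cL_H(y)=0$ unless $H$ is leafless. If $H$ is leafless, then grouping the slots by variable shows that the event of some pattern on $H$ occurs.

Let $F$ be an output of a turn. Write $F=\sum_{A\subseteq H}F_A$, where $F_A\triangleq\Pi_AE_{H\setminus A}F$. For each pattern on $H$, \eqref{eq:cond} gives $\|F_A\|_H\le\|\Pi_AF\|_A$. Also $\langle F_A,\cL_HF_B\rangle=0$ unless $A\cup B=H$, because $E_e\cL_H=0$. By Cauchy--Schwarz and Lemma~\ref{lem:count},
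\begin{align}
\sum_{|H|=\ell}|\langle F,\cL_HF\rangle|&\le q^{k\ell}X'_\ell\le100^{-\ell}&&(\ell\ge1),\label{eq:tail}\\
\sum_{|H|=\ell}\E\big[\mathbf 1_{H\text{ leafless}}\,\|F(y)\|^2\big]&\le X_\ell\le C^\ell&&(1\le\ell\le n/k).\label{eq:head}
\end{align}

We first show that the truncation errors are small under the $\YES$ distribution too. For a constant $\ell_0$, let $\cL'\triangleq\sum_{|H|\le\ell_0}\cL_H$. A union of two leafless sets is leafless. So $\cL'(y)^2$ is at most a constant times the number of leafless sets of size at most $2\ell_0$, counting the empty set. By \eqref{eq:head}, $\|\cL'\chi_t\|\le C'$ for a constant $C'$ that depends on $\ell_0$ but not on $n$ or $S$. With \eqref{eq:trunc} and \eqref{eq:tail}, this gives
\[
\|\chi_t\|_{\YES}^2=\langle\chi_t,\cL\chi_t\rangle\le C'Kp\,\delta+100^{-\ell_0}.
\]
Choose $\ell_0$ large, and then suppose that $S/n$ is below a small enough constant. Then $\delta$ is small enough that $Kp\,\delta\le0.01$ and $\|\chi_t\|_{\YES}\le0.01/(Kp)$ for every $t$.

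For every $y$ we have $\varphi_{Kp}=\psi_{Kp}+\sum_tU_{Kp}\cdots U_{t+1}\chi_t$. Hence $\|\varphi_{Kp}-\psi_{Kp}\|_{\YES}\le0.01$. Let $p_{\YES}$ and $p_{\NO}$ be the two acceptance probabilities. Applying \eqref{eq:tail} to $F=P\psi_{Kp}$, and then \eqref{eq:trunc}, we obtain
\[
\sqrt{p_{\YES}}\le0.01+\Big(\big(\sqrt{p_{\NO}}+0.01\big)^2+\tfrac1{99}\Big)^{1/2}.
\]
By Lemma~\ref{lem:gap}, a correct algorithm has $p_{\NO}\le1/3+o(1)$ and $p_{\YES}\ge2/3-o(1)$. This contradicts the last inequality, so $S=\Omega(n)$.
\end{proof}

\end{document}
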